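\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
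\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Dynamo action for the Vlasov-Maxwell-Landau system]{Dynamo action for the Vlasov-Maxwell-Landau system in a moving heat bath}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dynamo action has been established for many flows in magnetohydrodynamics, but no such theorem seems to be known for the kinetic equations of a plasma, where Ohm's law is not available and magnetic fluctuations undergo Landau damping. We prove dynamo theorems for the multi-species Vlasov-Maxwell-Landau system with Coulomb collisions, driven through a Fokker-Planck coupling to a heat bath in steady incompressible motion. The masses, charges, collision frequencies and speed of light are fixed and arbitrary. First, under a generic non-degeneracy condition, every unstable eigenvalue of the induction equation yields a nonlinear magnetic instability of the kinetic system at small Knudsen number, with asymptotically the same growth rate. This includes fast dynamos. Second, arbitrarily slow flows of ABC type are dynamos in long periodic boxes at every Knudsen number outside a discrete set. One of these dynamos depends on a single space variable, so the classical anti-dynamo theorems fail for the kinetic system. Third, arbitrarily slow flows sustain steady magnetic fields of zero mean and of any prescribed strength. The proofs rest on resolvent estimates obtained from a macro-micro decomposition and on an exact identity for the mean current.
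\end{abstract}

\subjclass[2020]{35Q83, 35Q84; 35B35, 76W05, 82D10}
\keywords{Vlasov-Maxwell-Landau system, dynamo, alpha effect, anti-dynamo theorems, nonlinear instability, macro-micro decomposition}

\maketitle
\tableofcontents
\thispagestyle{empty}

\section{Introduction}

A plasma with finitely many species is described at the kinetic level by distribution functions $F_s(t,x,v)\geq0$, $v\in\R^3$, coupled to an electromagnetic field $(E,B)(t,x)$. We consider a spatially periodic plasma immersed in a neutral medium of unit temperature. The medium moves with a given steady divergence-free velocity $w(x)$, which we call the wind. The governing equations are
\begin{equation}\label{vml}
\left\{
\begin{aligned}
&\partial_tF_s+v\cdot\nabla_xF_s+\frac{q_s}{m_s}(E+v\times B)\cdot\nabla_vF_s\\
&\hspace{2.5cm}=\sum_rQ_{sr}(F_r,F_s)+\kappa_s\nabla_v\cdot\Big(\frac{\nabla_vF_s}{m_s}+(v-w)F_s\Big),\\
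&\partial_tB+\nabla\times E=0,\quad \partial_tE-c^2\nabla\times B=-j,\quad \nabla\cdot E=\rho,\quad \nabla\cdot B=0,
\end{aligned}\right.
\end{equation}
where $(\rho,j)=\sum_sq_s\int(1,v)F_s\,dv$. The Landau operator for Coulomb collisions is
\[
Q_{sr}(F_r,F_s)=\frac{\nu_{sr}}{m_s}\nabla_v\cdot\int_{\R^3}\Phi(v-v_*)\Big\{F_r(v_*)\frac{\nabla F_s(v)}{m_s}-F_s(v)\frac{\nabla F_r(v_*)}{m_r}\Big\}\,dv_*,
\]
with $\Phi(v)=|v|^{-1}(I-|v|^{-2}v\otimes v)$. We fix once and for all the masses $m_s>0$, the charges $q_s\neq0$, the collision constants $\nu_{sr}=\nu_{rs}\geq0$ and $\kappa_s>0$, the speed of light $c>0$, and mean densities $n_s>0$ with $\sum_sq_sn_s=0$. No other relation between them is assumed. The Fokker-Planck term stirs the plasma and also removes the heat that the stirring produces.

At the fluid level, the magnetic field in a conductor with velocity $u$ and magnetic diffusivity $\eta>0$ obeys the induction equation
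\begin{equation}\label{ind}
\partial_tB=\cI_{u,\eta}B:=\nabla\times(u\times B)+\eta\Delta B,\qquad\nabla\cdot B=0.
\end{equation}
The dynamo problem asks for motions that amplify a small magnetic field or maintain a large one against dissipation. It underlies the theory of planetary, stellar and galactic magnetism, see \cite{Rincon}.

We first recall what is known for fluids. The anti-dynamo theorems of Cowling \cite{Cowling} and Zel'dovich \cite{Zeldovich} exclude axisymmetric fields and planar flows. Following the discovery of the alpha effect by Steenbeck-Krause-R\"adler \cite{SKR}, Childress \cite{Childress} and Roberts \cite{Roberts70,Roberts72} showed that periodic helical flows amplify fields of long wavelength. G\'erard-Varet \cite{GV} and G\'erard-Varet-Rousset \cite{GVR} proved nonlinear dynamo instabilities in magnetohydrodynamics. Recently Coti Zelati-Sorella-Villringer \cite{CSV1} gave a spectral treatment of the alpha effect. In \cite{CSV2} they constructed smooth steady flows on the torus which are fast dynamos, in the sense that the growth rate stays bounded below as $\eta\to0$.

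The plasma of galaxy clusters is only weakly collisional, and \eqref{ind} does not apply on scales comparable to the mean free path. Whether a kinetic plasma can act as a dynamo has been studied mainly by simulation. Rincon-Califano-Schekochihin-Valentini \cite{RCSV} and St-Onge-Kunz \cite{SK} observed amplification with kinetic ions and fluid electrons. With both species kinetic, Pusztai et al.\ \cite{Pusztai} found no amplification for two flows that are dynamos for \eqref{ind}, one of them the Roberts flow. They attributed this to Landau damping of the magnetic field and pointed to the need for a larger separation of scales. Growth has since been seen in fully kinetic turbulence, see \cite{Zhou,Bacchini}. In view of the anti-dynamo theorems, the kinetic problem is usually taken to require three space dimensions, cf.\ \cite[Section 6.1]{Rincon}.

On the mathematical side, the stability of Maxwellians for collisional plasmas without stirring was proved by Guo \cite{Guo03}, Strain-Guo \cite{SG}, Yang-Yu \cite{YY} and Duan \cite{Duan}. Ohm's law and magnetohydrodynamic limits are studied in Jang-Masmoudi \cite{JM}, Ars\'enio-Saint-Raymond \cite{ASR} and Zhang \cite{Zhang}. Collisionless plasmas also have instabilities that feed on a non-Maxwellian velocity distribution, see \cite{Weibel,HKN}. However, we are not aware of any proof that a flow can amplify or sustain a magnetic field by dynamo action in a kinetic model.

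In this paper we give such a proof for \eqref{vml}. We show that dynamos of the induction equation persist at small Knudsen number. We then show that the Roberts flow and related flows are dynamos at all Knudsen numbers outside a discrete set, provided that the box is long enough. The latter result includes a dynamo in one space dimension, which has no counterpart for \eqref{ind}. Finally we construct steady solutions in which a magnetic field of any given strength is maintained by an arbitrarily slow wind.

Section \ref{sec.2} introduces the macro-micro decomposition. Section \ref{sec.3} states the main results, Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}, and explains the method. Section \ref{sec.4} contains the basic estimates, and Section \ref{sec.5} treats the two asymptotic regimes and the passage from linear to nonlinear instability. The theorems are proved in Section \ref{sec.6}. The identity \eqref{Jid} for the mean current is derived in the appendix.

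\medskip
\noindent{\it Notations.} The letter $C$ denotes constants that may depend on the physical parameters and on the shape of the wind, but not on the small parameters or on the length of the box. We write $\T=\R/2\pi\Z$, and $\av f$ for the spatial average of a periodic function. A bar denotes complex conjugation. The standard basis of $\R^3$ is $e_1,e_2,e_3$, the rotation by the angle $\theta$ about $e_3$ is $R_\theta$, and $\partial_\varphi=(e_3\times v)\cdot\nabla_v$. The symbols $m,q,\kappa$ stand for the families $(m_s),(q_s),(\kappa_s)$, which are multiplied componentwise, and $\mathbf1_s$ is the family equal to $1$ for the species $s$ and to $0$ for the others. We fix a smooth radial function $\chi$ with compact support, equal to $1$ near the origin, and put $\chi_\ell(v)=\chi(v/\ell)$.

\section{Macro-micro decomposition}\label{sec.2}

We write
\[
F_s=M_s(1+h_s),\qquad M_s(v)=n_s\Big(\frac{m_s}{2\pi}\Big)^{3/2}\ee^{-m_s|v|^2/2}.
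\]
Let $H=\bigoplus_sL^2(M_s\,dv)$, with norm $|\cdot|$ and bilinear pairing $\langle h,g\rangle=\sum_s\int h_sg_sM_s\,dv$. Let $V=\{h\in H:\nabla_vh\in H\}$, and let $V'\supset H$ be its dual. The bath exchanges momentum and energy with the plasma, so only the numbers of particles are conserved. The macroscopic and microscopic projections are therefore
\[
(P_0h)_s=n_s^{-1}\langle h,\mathbf1_s\rangle,\qquad P_1=I-P_0.
\]
We set $V_1=P_1V$ and $V_1'=\{S\in V':P_0S=0\}$. We shall use the standard facts that $V$ is compactly embedded in $H$, that $C_c^\infty$ is dense in $V$, and that
\begin{equation}\label{gauss}
|P_1h|\leq C|\nabla_vh|,\qquad|vh|\leq C|h|_V.
\end{equation}
The charge and the current are $\rho[h]=\langle h,q\rangle$ and $j[h]=\langle h,qv\rangle$. We also put $\omega^2=\sum_sq_s^2n_s$.

Define
\[
\tau_wh=m(w\cdot v)h-w\cdot\nabla_vh,\qquad\Omega_Bh=\frac qm(v\times B)\cdot\nabla_vh,
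\]
so that $\langle\tau_wh,g\rangle=\langle h,w\cdot\nabla_vg\rangle$ and $\Omega_B$ is antisymmetric. Let $\Gamma(f,h)_s=M_s^{-1}\sum_rQ_{sr}(M_rf_r,M_sh_s)$. Since $\Phi(v)v=0$, we have
\begin{equation}\label{Gamma}
\langle\Gamma(f,h),g\rangle=-\sum_{s,r}\frac{\nu_{sr}}{m_s}\iint\nabla g_s\cdot\Phi(v-v_*)\Big\{f_{r*}\frac{\nabla h_s}{m_s}-h_s\frac{(\nabla f_r)_*}{m_r}\Big\}M_sM_{r*}\,dv_*dv,
\end{equation}
where a star indicates evaluation at $v_*$. The linearized collision operator is given by
\[
Lh=L^bh-\Gamma(1,h)-\Gamma(h,1),\qquad\langle L^bh,g\rangle=\Big\langle\frac\kappa m\nabla_vh,\nabla_vg\Big\rangle.
\]
For the unknown $U=(h,E,B)$, the system \eqref{vml} becomes
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&\partial_th+v\cdot\nabla_xh+Lh-qv\cdot E=\kappa\tau_w(1+h)+\cN(U),\\
&\partial_tB+\nabla\times E=0,\quad\partial_tE-c^2\nabla\times B=-j[h],\quad\nabla\cdot E=\rho[h],\quad\nabla\cdot B=0,
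\end{aligned}\right.
\end{equation}
with the quadratic term
\[
\cN(U)=\frac qm\tau_Eh-\Omega_Bh+\Gamma(h,h).
\]
We denote by $\cN(U,U')$ the associated symmetric bilinear map. The right-hand side of the first equation in \eqref{sys} is purely microscopic. The notation $(\partial_t+\cA)U=S$ means that $U$ satisfies all the equations in \eqref{sys} with this right-hand side replaced by $S$.

After symmetrization in $(s,v)\leftrightarrow(r,v_*)$, the Landau part of $\langle Lh,g\rangle$ equals
\[
\frac12\sum_{s,r}\nu_{sr}\iint\Big(\frac{\nabla g_s}{m_s}-\frac{(\nabla g_r)_*}{m_r}\Big)\cdot\Phi(v-v_*)\Big(\frac{\nabla h_s}{m_s}-\frac{(\nabla h_r)_*}{m_r}\Big)M_sM_{r*}\,dv_*dv.
\]
Hence $L$ is symmetric, $LP_0=0$, and
\begin{equation}\label{coer}
\langle Lh,\bar h\rangle\geq C^{-1}|\nabla_vh|^2.
\end{equation}
By \eqref{gauss} and Lemma \ref{lem.bil} below, $L:V_1\to V_1'$ is an isomorphism. It commutes with orthogonal transformations of $v$. The matrix $d_{sr}=\langle L^{-1}(v_1\mathbf1_r),v_1\mathbf1_s\rangle$ is symmetric and positive definite. We define the Spitzer function, the conductivity and the magnetic diffusivity by
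\begin{equation}\label{sigma}
\psi=L^{-1}(qv_1),\qquad\sigma=\langle\psi,qv_1\rangle=\sum_{s,r}q_sd_{sr}q_r>0,\qquad\eta=\frac{c^2}\sigma.
\end{equation}
The function $\psi$ is odd and invariant under rotations about $e_1$, so that $\Omega_{e_1}\psi=0$. Moreover $j[L^{-1}(qv\cdot E)]=\sigma E$.

The next lemma expresses Galilean invariance.

\begin{lemma}\label{lem.gal}
For constant vectors $w$ and $B$ one has
\begin{equation}\label{gal0}
L(mw\cdot v)=\kappa\,mw\cdot v=\kappa\tau_w1,\qquad\Omega_B(mw\cdot v)=-qv\cdot(w\times B),\qquad j[mw\cdot v]=0.
\end{equation}
If each $h_s$ is constant or belongs to $C_c^\infty$, then
\begin{equation}\label{gal}
\kappa\tau_wh+\Gamma(mw\cdot v,h)+\Gamma(h,mw\cdot v)=L\tau_wh-\tau_wLh.
\end{equation}
\end{lemma}

\begin{proof}
We have $M\tau_wh=-w\cdot\nabla_v(Mh)$, and $Q_{sr}$ commutes with translations. Thus $\tau_w\Gamma(f,h)=\Gamma(\tau_wf,h)+\Gamma(f,\tau_wh)$. Together with $L^b\tau_w-\tau_wL^b=\kappa\tau_w$, this gives \eqref{gal}. The Landau part of $L$ vanishes on $mw\cdot v$ by its symmetrized form. The rest of \eqref{gal0} follows from the definitions and from $\sum_sq_sn_s=0$.
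\end{proof}

\section{Main results}\label{sec.3}

The wind will be a $2\pi$-periodic function of $y=\eps x$ or $y=kx$, and all spatial norms are taken in the variable $y$. For $U=(h,E,B)$ we put
\[
\|U\|_0=\|(h,E,B)\|_{H^2_y(H\times\CC^6)},\quad\|U\|_1=\|(\nabla_vh,E)\|_{H^2_y(H^{\oplus3}\times\CC^3)},\quad\|U\|=\|U\|_0+\|U\|_1.
\]
Let $\cX=H^2_y(V\times\CC^6)$, with the norm $\|\cdot\|$, and let $\cY=H^2_y(V_1')$. The linearization at $U$ of the right-hand side of \eqref{sys} is
\[
\cP_UY=\kappa\tau_wh+2\cN(U,Y),\qquad Y=(h,E,B).
\]
A real solution is called non-negative if $F_s\geq0$ for all $s$.

\begin{definition}\label{def}
A non-negative steady solution $U_*\in\cX$ of \eqref{sys} is a dynamo with exponent $\lambda$, where $\re\lambda>0$, if the following two properties hold.
\begin{itemize}
\item[(i)] There is $Y_\lambda=(h_\lambda,E_\lambda,B_\lambda)\in\cX$ with $(\lambda+\cA)Y_\lambda=\cP_{U_*}Y_\lambda$ and $\re B_\lambda\neq0$.
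\item[(ii)] The nonlinear system \eqref{sys} has a non-negative solution $U\in L^2_{\rm loc}((-\infty,t_0];\cX)$, continuous in the norm $\|\cdot\|_0$, such that
\[
\|U(t)-U_*-\re(\ee^{\lambda t}Y_\lambda)\|_0=o(\ee^{t\re\lambda})\quad\text{as }t\to-\infty.
\]
\end{itemize}
\end{definition}

Thus arbitrarily small perturbations of a dynamo develop a magnetic perturbation of fixed size. By Faraday's law this perturbation has zero mean.

\subsection{Dynamo in the fluid regime}

We regard $\cI_{u,\eta}$ as an operator on divergence-free fields of zero mean on $\T^3$, with $\eta$ given by \eqref{sigma}. In the first theorem $\eps$ is proportional to the Knudsen number.

\begin{theorem}\label{thm1}
Let $u$ be a smooth real divergence-free field on $\T^3$. Assume that $\cI_{u,\eta}$ has an eigenvalue $\mu_0$ with $\re\mu_0>0$, and that $0$ is not an eigenvalue. Then, for all sufficiently small $\eps>0$, the system \eqref{sys} on $(\eps^{-1}\T)^3$ with the wind $w(x)=\eps u(\eps x)$ has a steady solution
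\[
U_\eps=(\eps\,mu\cdot v,0,0)+O(\eps^2)\quad\text{in }\cX
\]
which is a dynamo with exponent $\lambda_\eps=\eps^2(\mu_0+o(1))$.
\end{theorem}

By \cite{CSV2} there are a smooth divergence-free field $u$ on $\T^3$ and a number $\gamma_0>0$ such that $\cI_{u,\eta'}$ has an eigenvalue of real part at least $\gamma_0$ for every small $\eta'>0$. This fact is used only in the following corollary.

\begin{corollary}\label{cor}
Let $u$ be this field. For all large $\Lambda$ outside a discrete set and all $\eps\leq\eps_0(\Lambda)$, the wind $w(x)=\eps\Lambda u(\eps x)$ drives a dynamo with
\[
\re\lambda\geq\frac{\gamma_0}{2\|\nabla u\|_{L^\infty}}\,\|\nabla_xw\|_{L^\infty}.
\]
\end{corollary}

The growth rate is thus a fixed fraction of the turnover rate, at arbitrarily large magnetic Reynolds number $\Lambda/\eta$.

\subsection{Dynamo in the kinetic regime}

For $(A_1,A_2)\in\R^2\setminus\{0\}$ consider the ABC flow $W=W^1+W^2+W^3$, where
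\begin{equation}\label{abc}
\begin{gathered}
W^1=A_1(0,\sin y_1,\cos y_1),\qquad W^2=A_1(-\sin y_2,0,\cos y_2),\\
W^3=A_2(\cos y_3,-\sin y_3,0).
\end{gathered}
\end{equation}
It is the Roberts flow if $A_2=0$, and a planar shear flow if $A_1=0$. We take $y=kx$, where the wave number $k>0$ is proportional to the Knudsen number and need not be small.

The first-order response of the plasma to the wind $w=W(kx)$, in a uniform magnetic field $B_0=\beta e_1$, is the periodic solution $U^{(1)}=(h,E,b)$ with zero mean of
\begin{equation}\label{cell}
\left\{
\begin{aligned}
&(v\cdot\nabla_x+L+\Omega_{B_0})h-qv\cdot E=\kappa\,mw\cdot v,\\
&\nabla\times E=0,\quad\nabla\cdot E=\rho[h],\quad c^2\nabla\times b=j[h],\quad\nabla\cdot b=0.
\end{aligned}\right.
\end{equation}
It exists and is unique by Section \ref{sec.T}. The mean current along $B_0$ at second order, and its derivative at $\beta=0$, are
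\begin{equation}\label{J}
J(\beta,k)=\av\big\langle\kappa\tau_wh+\cN(U^{(1)}),\psi\big\rangle,\qquad\alpha(k)=\partial_\beta J(0,k).
\end{equation}

\begin{proposition}\label{prop.J}
The function $J$ is real analytic on $\R\times(0,\infty)$. As $k\to0$,
\begin{align*}
&\alpha(k)=-\frac{\sigma^2A_1^2}{c^2k}+O(1)&&\text{if }A_1\neq0,\\
&\alpha(k)=-\frac{A_2^2}2k+O(k^2),\qquad J(\beta,k)=-\frac{A_2^2}2\beta k+O(k^2)&&\text{if }A_1=0,
\end{align*}
locally uniformly in $\beta$. In particular $\alpha$ has only finitely many zeros in each interval $(0,k_0]$. The same is true of $J(\beta,\cdot)$ if $A_1=0$ and $\beta\neq0$.
\end{proposition}

\begin{theorem}\label{thm2}
Fix $k>0$ with $\alpha=\alpha(k)\neq0$. For all sufficiently small $\delta>0$, the system \eqref{sys} with the wind $w(x)=\delta W(kx)$ has a steady solution $U_\delta=O(\delta)$ of period $2\pi/k$ in each variable. For every integer
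\[
N\geq\frac{2c^2k}{|\alpha|\delta^2},
\]
this solution is a dynamo on the torus with periods $(2\pi/k,\,2\pi/k,\,2\pi N/k)$, and
\begin{equation}\label{rate}
\re\lambda=\frac k{\sigma N}\Big(|\alpha|\delta^2-\frac{c^2k}N+O(\delta^3)\Big),\qquad B_\lambda=\ee^{iKx_3}\big(e_1+ie_2+O(\delta)\big).
\end{equation}
Here $K=\pm k/N$ has the sign of $\alpha$. If $A_1=0$, then $U_\delta$ and the growing solution are independent of $x_1$ and $x_2$.
\end{theorem}

\begin{remark}
If $A_1=0$, the flow is planar and is excluded for \eqref{ind} by Zel'dovich's theorem. For a field $B(t,x_3)$ of zero mean, \eqref{ind} is even the heat equation. The kinetic dynamo works because the motion across $B$ polarizes the plasma and the wind transports the resulting charge. This convection current is the first term in \eqref{Jid}, and it is discarded in magnetohydrodynamics. The effect is weak, since for small $k$ the theorem requires $N$ of order $c^2/\delta^2$.
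\end{remark}

\subsection{Steady fields of large amplitude}

\begin{theorem}\label{thm3}
Let $(A_1,A_2)=(0,1)$, let $\beta>0$ be arbitrary, and fix $k>0$ with $J=J(\beta,k)\neq0$. For every sufficiently large integer $N$ there is $\delta_N>0$, with
\[
\delta_N^2=\frac{c^2\beta k}{N|J|}\,(1+o(1))\quad\text{as }N\to\infty,
\]
such that \eqref{sys} with the wind $\delta_NW(kx)$ has a non-negative steady solution $(h,E,B)\in C(\R;V\times\R^6)$ in the sense of distributions. It depends on $x$ only through $x_3$, has period $2\pi N/k$, and satisfies $\av B=0$ and
\[
\sup_{x_3}\Big(|h|_V+|E|+\big|B-\beta(\cos Kx_3,-\sin Kx_3,0)\big|\Big)\leq C\delta_N.
\]
Here $K=\pm k/N$ has the sign of $J$, and $C$ depends on $\beta$ and $k$.
\end{theorem}

\begin{remark}
The ratio of the magnetic energy to the kinetic energy of the flow tends to infinity with $N$. The same wind also admits a steady solution with $B=O(\delta_N)$, constructed in Section \ref{sec.pf2}. Steady solutions with given particle numbers and zero magnetic flux are therefore not unique, however slow the wind is.
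\end{remark}

\begin{remark}
The constants $\kappa_s$ may be arbitrarily small compared with the Coulomb collision frequencies, but our thresholds depend on them. We do not treat a plasma without a heat bath or without collisions. We also leave open the stability of the solutions in Theorem \ref{thm3}.
\end{remark}

\subsection{Strategy of the proof}

Every term that involves the wind or the nonlinearity is microscopic. For a microscopic source of frequency $\xi$, we show that $P_1h$ and $E$ stay bounded as $\xi\to0$, while $P_0h$ and $B$ lose one power of $|\xi|$. Each product in $\cN$ contains a factor of the first kind. In Theorem \ref{thm1} the wind and the frequency are both of order $\eps$, so the wind acts at leading order only through $(P_0h,B)$. This action is compact and converges in operator norm, and the limit problem reduces to \eqref{ind}.

For Theorem \ref{thm2} we use the Bloch wave ansatz of Roberts \cite{Roberts70}, see also \cite{CSV1}. A screw symmetry separates the magnetic mode from the density modes and leaves a scalar equation. The main difficulty is to show that $\alpha$ does not vanish, since we have no explicit formula for the resolvent of the Landau operator. Galilean invariance gives the identity \eqref{Jid}, in which the terms that are not explicit are of lower order as $k\to0$. Analyticity then covers all Knudsen numbers outside a discrete set. Nonlinear instability follows from a high-order expansion in the manner of Grenier \cite{Grenier}, carried out from $t=-\infty$ so that non-negativity is automatic.

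For Theorem \ref{thm3} we pass to a frame that rotates with the magnetic field along the $x_3$-axis. The large field is constant in this frame. The rotation adds a term which is unbounded from $V$ to $V'$, but it is antisymmetric and does not affect the estimates.

\section{Basic estimates}\label{sec.4}

\subsection{Estimates on collision and force terms}

\begin{lemma}\label{lem.bil}
The terms $\tau_wh$, $\Omega_Bh$ and $\Gamma(f,h)$ belong to $V_1'$, and
\[
|\tau_wh|_{V'}\leq C|w||h|,\quad|\Omega_Bh|_{V'}\leq C|B||\nabla_vh|,\quad|\Gamma(f,h)|_{V'}\leq C(|f||\nabla_vh|+|\nabla_vf||h|).
\]
Consequently
\begin{equation}\label{bil}
\|\cN(U,U')\|_{\cY}\leq C\big(\|U\|_0\|U'\|_1+\|U\|_1\|U'\|_0\big).
\end{equation}
If the torus consists of several cubes of side $2\pi$ and $U$ is $2\pi$-periodic, the norms of $U$ may be taken over one cube, and $C$ is independent of the number of cubes.
\end{lemma}

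\begin{proof}
The first two bounds follow from the definitions and \eqref{gauss}. For the third we apply the Cauchy-Schwarz inequality in \eqref{Gamma} and use $\sup_v\int|v-v_*|^{-2}M_r(v_*)\,dv_*<\infty$. Finally we use the product estimate in $H^2$ on each cube and sum the squares.
\end{proof}

\subsection{Estimates on the stationary transport operator}\label{sec.T}

Consider
\[
T=i\xi\cdot v+L+\Omega_{B_0}+Kv_3\partial_\varphi,\qquad\xi\in\R^3,\quad K\in\R,
\]
where either $K=0$ or $\xi\in\R e_3$. The vector $B_0\in\CC^3$ lies in a bounded set, and $|\im B_0|$ is at most a small constant. If $K\neq0$, the equation $Tg=S$ is understood in the sense of distributions.

\begin{lemma}\label{lem.T}
Let $\xi\neq0$. For every $S\in V'$ the equation $Tg=S$ has a unique solution $g\in V$, and $|g|_V\leq C(1+|\xi|^{-1})^2|S|_{V'}$. If $S\in V_1'$, then
\begin{equation}\label{Test}
|\nabla_vg|\leq C|S|_{V'},\qquad|P_0g|\leq C(1+|\xi|^{-1})|S|_{V'}.
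\end{equation}
If $\xi=0$ and $S\in V_1'$, there is a unique solution in $V_1$, and $|g|_V\leq C|S|_{V'}$. The constants are independent of $\xi$ and $K$.
\end{lemma}

\begin{proof}
We first replace $v_3$ in the last term of $T$ by $\max\{-\ell,\min\{v_3,\ell\}\}$. The resulting operator $T_\ell$ is bounded from $V$ to $V'$. We have $|\re\langle\Omega_{B_0}g,\bar g\rangle|\leq C|\im B_0||\nabla_vg|^2$, because only $P_1g$ contributes. Hence \eqref{coer} gives
\begin{equation}\label{T1}
|\nabla_vg|^2\leq C\re\langle T_\ell g,\bar g\rangle.
\end{equation}
Next we pair $T_\ell g=S$ with $|\xi|^{-1}(\xi\cdot v)\mathbf1_s$. The last term of $T_\ell$ drops out, and $P_0g$ contributes $i|\xi|n_sm_s^{-1}(P_0g)_s$. Therefore
\begin{equation}\label{T2}
|P_0g|\leq C(1+|\xi|^{-1})|\nabla_vg|+C|\xi|^{-1}|S|_{V'}.
\end{equation}
The stated bounds follow from \eqref{T1} and \eqref{T2}, since $|\langle S,\bar g\rangle|\leq C|S|_{V'}|\nabla_vg|$ for $S\in V_1'$. The operator $T_\ell+P_0$ is coercive and $P_0$ has finite rank. So $T_\ell$ is Fredholm of index zero, and it is invertible for $\xi\neq0$. For $\xi=0$ it is coercive on $V_1$. A weak limit as $\ell\to\infty$ solves $Tg=S$.

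For uniqueness, we pair $Tg=0$ with $\chi_\ell\bar g$. The term with $\partial_\varphi$ has zero real part, and $\chi_\ell g\to g$ in $V$. Thus $\nabla_vg=0$ and then $(\xi\cdot v)g=0$. This gives $g=0$ in both cases.
\end{proof}

An electrostatic field can be absorbed into the unknown. For $\xi\neq0$, the system
\[
Th-qv\cdot E=S,\qquad E=-i\xi\phi,\qquad|\xi|^2\phi=\rho[h]
\]
is equivalent to
\begin{equation}\label{subst}
Tg=S,\qquad\phi=\frac{\rho[g]}{|\xi|^2+\omega^2},\qquad h=g-q\phi.
\end{equation}
If $S\in V_1'$, pairing the equation with $q\chi_\ell$ and letting $\ell\to\infty$ gives $\xi\cdot j[h]=0$. In particular \eqref{cell} is uniquely solvable.

\subsection{Estimates on the resolvent}

For a single Fourier mode in $x$, the equation $(z+\cA)U=S$ reads
\begin{equation}\label{res}
\left\{
\begin{aligned}
&(z+i\xi\cdot v+L)h-qv\cdot E=S,\\
&zB+i\xi\times E=0,\quad zE-c^2i\xi\times B=-j[h],\quad i\xi\cdot E=\rho[h],\quad\xi\cdot B=0.
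\end{aligned}\right.
\end{equation}
For $S\in V_1'$ the first equation implies $z\rho+i\xi\cdot j=0$. If $\xi\neq0$ and $2|z|\leq c|\xi|$, the second line is then equivalent to
\begin{equation}\label{fields}
E=-\frac{i\xi\rho}{|\xi|^2}-\frac{zj_\perp}{z^2+c^2|\xi|^2},\qquad B=\frac{i\xi\times j}{z^2+c^2|\xi|^2}.
\end{equation}
Here and below $\parallel$ and $\perp$ denote the components parallel and orthogonal to $\xi$.

\begin{lemma}\label{lem.res}
Let $S\in V_1'$, and let $\re z>0$ or $z=0$. If $z=0$ and $\xi=0$, impose $P_0h=0$ and $B=0$. Then \eqref{res} has a unique solution, and
\begin{equation}\label{res1}
|\nabla_vh|^2+\re z\,(|h|^2+|E|^2+|B|^2)\leq C|S|_{V'}^2.
\end{equation}
If $\xi\neq0$ and $2|z|\leq c|\xi|$, then
\begin{equation}\label{res2}
|E|\leq C|S|_{V'},\qquad|P_0h|+|B|\leq C(1+|\xi|^{-1})|S|_{V'}.
\end{equation}
If $\xi=0$ and $|z|\leq1$, then $P_0h=0$, $B=0$ and $|E|\leq C|S|_{V'}$.
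\end{lemma}

\begin{proof}
Pairing the first three equations with $\bar h$, $c^2\bar B$ and $\bar E$, we obtain
\begin{equation}\label{energy}
\re z\,(|h|^2+|E|^2+c^2|B|^2)+\langle Lh,\bar h\rangle=\re\langle S,\bar h\rangle.
\end{equation}
This proves \eqref{res1}. For $\re z>0$ the Lax-Milgram lemma solves these three equations, and they imply the last two. For $z=0$ and $\xi\neq0$ we use \eqref{subst} and \eqref{fields}. For $z=0$ and $\xi=0$ we have $h=L^{-1}(S+qv\cdot E)$, and the condition $j[h]=0$ determines $E$ because $\sigma>0$.

Now pair the first equation with $v\mathbf1_s$ and use \eqref{res1}. This gives
\begin{equation}\label{mom}
|i\xi(P_0h)_s-q_sE|\leq C(1+|z|+|\xi|)|S|_{V'},
\end{equation}
which yields the bound for $\xi=0$. Multiplying by $q_sn_s$, summing over $s$ and using $\rho=i\xi\cdot E$, we find for $2|z|\leq c|\xi|$ that
\[
(|\xi|^2+\omega^2)|E_\parallel|+\omega^2|E_\perp|\leq C(1+|\xi|)|S|_{V'}.
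\]
Since $|j|\leq C|\nabla_vh|$, formula \eqref{fields} also gives $|E_\perp|+|B|\leq C|\xi|^{-1}|S|_{V'}$. These bounds control $E$ and $B$, and \eqref{mom} then controls $P_0h$.
\end{proof}

On any torus, Lemma \ref{lem.res} defines a bounded solution operator $\cR(z):\cY\to\cX$, which is holomorphic for $\re z>0$.

\subsection{Non-negativity}

\begin{lemma}\label{lem.pos}
There is $\vartheta>0$ with the following property. Let $U$ be a real periodic solution of \eqref{sys} on $(-\infty,t_0]$, with the regularity in Definition \ref{def}. Suppose that, for all $t\leq t_0$,
\[
\sup_x\,(|w|+|E|+|h|)\leq\vartheta,\qquad\int_{t-1}^t\sup_x|\nabla_vh|^2\,dt'\leq\vartheta^2.
\]
Then $U$ is non-negative. Only the kinetic equation is used, and a term $Kv_3\partial_\varphi h$ may be added to its left-hand side.
\end{lemma}

\begin{proof}
The function $f=1+h$ satisfies
\[
\partial_tf+v\cdot\nabla_xf+\Omega_Bf+Kv_3\partial_\varphi f+L^bf=\kappa\tau_wf+\frac qm\tau_Ef+\Gamma(f,f).
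\]
Let $g=\max\{-f,0\}$. We pair this equation with $-\chi_\ell g$, integrate in $x$ and let $\ell\to\infty$. The three transport terms vanish, and we get
\[
\frac12\frac d{dt}\int|g|^2dx+\int\langle L^bg,g\rangle\,dx=\int\Big\langle\kappa\tau_wg+\frac qm\tau_Eg+\Gamma(f,g),g\Big\rangle dx.
\]
By \eqref{Gamma} we have $\langle\Gamma(1,g),g\rangle\leq0$ and $|\langle\Gamma(h,g),g\rangle|\leq C(|h||\nabla_vg|+|\nabla_vh||g|)|\nabla_vg|$. By Chebyshev's inequality, $g_s(t,x,\cdot)$ vanishes on a set that carries half of the mass of $M_s$. Thus $|g|\leq C|\nabla_vg|$. For small $\vartheta$ it follows that
\[
\frac d{dt}\int|g|^2dx\leq\Big(-C^{-1}+C\sup_x|\nabla_vh|^2\Big)\int|g|^2dx.
\]
Since $\int|g|^2dx$ stays bounded as $t\to-\infty$, Gronwall's lemma gives $g=0$.
\end{proof}

\section{Uniform estimates and asymptotics}\label{sec.5}

\subsection{Fluid limit of the resolvent}

In this subsection $y=\eps x\in\T^3$, so that $\xi=\eps n$ with $n\in\Z^3$, and $\nabla=\nabla_y$. The wind is $\eps u$. We take $z=\eps^2\mu$, where $\mu=0$ or $\mu$ lies in a fixed compact subset of $\{\re\mu>0\}$. For small $\eps$, Lemma \ref{lem.res} gives
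\begin{equation}\label{scaled}
\|\cR(\eps^2\mu)S\|_1+\eps\|\cR(\eps^2\mu)S\|_0\leq C\|S\|_{\cY}.
\end{equation}
For $\cR(\eps^2\mu)S=(h,E,B)$ we put $\cC_\eps(\mu)S=(\eps P_0h,\eps B)\in H^2_y$.

\begin{lemma}\label{lem.lim}
As $\eps\to0$, the operators $\cC_\eps(\mu)$ converge in norm, uniformly in $\mu$, to a compact operator $\cC_0(\mu)$. One has $\cC_0(\mu)S=(a,B)$, where $(a,g,E,B)$ is the unique solution of
\begin{equation}\label{limit}
\left\{
\begin{aligned}
&\mu a+P_0(v\cdot\nabla g)=0,\qquad Lg+v\cdot\nabla a-qv\cdot E=S,\qquad\rho[a]=0,\\
&\mu B+\nabla\times E=0,\qquad c^2\nabla\times B=j[g],\qquad\nabla\cdot B=0,
\end{aligned}\right.
\end{equation}
with $P_1a=0$, $P_0g=0$, $\av a=0$ and $\av B=0$.
\end{lemma}

\begin{proof}
Each Fourier mode of a solution of \eqref{limit} satisfies
\[
\re\mu\,(|a|^2+c^2|B|^2)+\langle Lg,\bar g\rangle=\re\langle S,\bar g\rangle.
\]
If $S=0$, this gives $g=0$, hence $B=0$ and $\nabla a_s=q_sE$. The condition $\rho[a]=0$ then gives $E=0$ and $a=0$. This proves uniqueness.

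Take one mode $n$ of $\cR(\eps^2\mu)S$, put $a=\eps P_0h$ and $g=P_1h$, and write $B$ in place of $\eps B$. Then \eqref{res} becomes \eqref{limit}, except for an additional term $\eps(\mu a+\eps\mu g+in\cdot vg)$ in the second equation, and terms of order $\eps^2|E|$ in the third and the fifth. By Lemma \ref{lem.res},
\begin{equation}\label{tail}
|g|_V+|E|\leq C|S|_{V'},\qquad|a|+|B|\leq C(\eps+|n|^{-1})|S|_{V'},
\end{equation}
and $(a,B)=0$ if $n=0$. Weak limits therefore solve \eqref{limit} and satisfy \eqref{tail} with $\eps=0$.

Fix $n$, and take sequences $\eps_l\to0$, $\mu_l\to\mu$ and $S_l\rightharpoonup S$ in $V_1'$. By uniqueness, both $\cC_{\eps_l}(\mu_l)S_l$ and $\cC_0(\mu_l)S_l$ converge to $\cC_0(\mu)S$. The convergence is strong, since they lie in a finite-dimensional space. This proves uniform convergence in norm on each mode. By \eqref{tail} the high modes are uniformly small. The convergence on $\cY$ and the compactness of $\cC_0(\mu)$ follow.
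\end{proof}

We now define
\[
U^0=(\eps\,mu\cdot v,0,0),\qquad\cP_0(a,B)=L(a\,mu\cdot v)+qv\cdot(u\times B),\qquad\cK(\mu)=\cP_0\cC_0(\mu).
\]
For $Y=(h,E,B)$, Lemma \ref{lem.gal} applied to $P_0h$ and Lemma \ref{lem.bil} give
\[
\|\cP_{U^0}Y-\cP_0(\eps P_0h,\eps B)\|_{\cY}\leq C\eps\|Y\|_1.
\]
Combining this with \eqref{bil}, \eqref{scaled} and Lemma \ref{lem.lim}, we obtain
\begin{equation}\label{conv}
\big\|\cP_U\cR(\eps^2\mu)-\cK(\mu)\big\|_{\cY\to\cY}\to0\qquad\text{if }\|U-U^0\|=O(\eps^2),
\end{equation}
uniformly in $\mu$.

\begin{lemma}\label{lem.ker}
The operator $I-\cK(\mu)$ has a non-trivial kernel if and only if $\mu$ is an eigenvalue of $\cI_{u,\eta}$. If $S\neq0$ is in this kernel, then $\cC_0(\mu)S=(0,B)$ and $B$ is an eigenfunction.
\end{lemma}

\begin{proof}
Let $S=\cP_0(a,B)$ in \eqref{limit}. Then $g=a\,mu\cdot v+L^{-1}(v\cdot X)$, where $X_s=q_s(E+u\times B)-\nabla a_s$. Define $\phi$ by $-\Delta\phi=\nabla\cdot(E+u\times B)$. The first equation in \eqref{limit} becomes
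\[
n_s(\mu+u\cdot\nabla)a_s=\sum_rd_{sr}\Delta(a_r+q_r\phi).
\]
We multiply by $\bar a_s+q_s\bar\phi$, sum over $s$, integrate and take real parts. The term with $\bar\phi$ on the left vanishes because $\rho[a]=0$. Since $\nabla\cdot u=0$ and $(d_{sr})$ is positive definite, each $a_s+q_s\phi$ is constant. Using $\rho[a]=0$ and $\av a=0$, we conclude that $a=0$. Then $c^2\nabla\times B=\sigma(E+u\times B)$, and so $\mu B=\cI_{u,\eta}B$. Also $B\neq0$ if $S\neq0$.

Conversely, let $B$ be an eigenfunction. Then $a=0$, $E=\eta\nabla\times B-u\times B$ and $g=\eta L^{-1}(qv\cdot\nabla\times B)$ solve \eqref{limit} with $S=qv\cdot(u\times B)$. Hence $\cC_0(\mu)S=(0,B)$, so that $S\neq0$ and $S=\cK(\mu)S$.
\end{proof}

\subsection{Estimate on the mean current}

\begin{proof}[Proof of Proposition \ref{prop.J}]
For $K=0$ the operator $T:V\to V'$ is affine in $(\xi,B_0)$ and invertible. Thus $J$ is analytic by \eqref{subst}, and it is holomorphic in $\beta$ on a disc around $0$ that does not depend on $k$.

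In \eqref{cell} we write $h=mw\cdot v+r$ and $E'=E+w\times B_0$. By \eqref{gal0},
\begin{equation}\label{req}
(v\cdot\nabla_x+L+\Omega_{B_0})r-qv\cdot E'=S_w:=-m\,v\cdot\nabla_x(w\cdot v),
\end{equation}
and $\rho[h]=\rho[r]$, $j[h]=j[r]$. The source $S_w$ is even in $v$ and of size $O(k)$. It is microscopic because $\nabla\cdot w=0$. We claim that
\begin{equation}\label{Jid}
J=\av\Big(w_1\rho[h]+\sigma(w\times b)_1+\langle v\cdot\nabla_xr,w\cdot\nabla_v\psi\rangle+\big\langle\cN(r,E',b),\psi\big\rangle\Big).
\end{equation}
This is proved in Section \ref{sec.7}. The three parts $W^i$ of \eqref{abc} depend on different coordinates and have zero mean. Hence $J=J_1+J_2+J_3$, where $J_i$ is computed with $w=W^i(kx)$ alone.

\medskip
\noindent{\it Step 1.} Let $i=2$ or $i=3$, and let $\beta$ be bounded with small imaginary part. Then $w\times B_0=-\beta k^{-1}\nabla_xw_1$. Writing $E=-\nabla_x\phi$, we have $E'=-\nabla_x\phi'$ with $\phi'=\phi+\beta k^{-1}w_1$. The function $g=r+q\phi'$ solves $(v\cdot\nabla_x+L+\Omega_{B_0})g=S_w$. We split it as
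\[
g=g_0+g_1,\qquad g_0=(L+\Omega_{B_0})^{-1}S_w\in V_1.
\]
Here $g_0$ is even and of size $O(k)$. The source $-v\cdot\nabla_xg_0$ of the equation for $g_1$ is odd and of size $O(k^2)$. By \eqref{Test}, $P_1g_1=O(k^2)$ and $P_0g_1=O(k)$ in $V$. Gauss's law $k^2\phi=\rho[r]$ gives
\[
(k^2+\omega^2)\phi'=\rho[g]+\beta kw_1=O(k).
\]
It follows that
\[
r=O(k),\qquad E'=O(k^2),\qquad\rho[h]=-\beta kw_1+O(k^3),\qquad j[h]=j[g_1]=O(k^2),
\]
and hence $b=O(k)$. Both $w$ and $b$ are orthogonal to $e_i$, so $(w\times b)_1=0$. The last two terms in \eqref{Jid} are $O(k^2)$. Therefore
\begin{equation}\label{J23}
J_2+J_3=-\tfrac12(A_1^2+A_2^2)\beta k+O(k^2).
\end{equation}

\medskip
\noindent{\it Step 2.} Let $i=1$, and let $\beta$ be complex with $|\beta|\leq k$. The map $v\mapsto(v_1,-v_2,-v_3)$ commutes with $T$ and changes the sign of the source in \eqref{cell}. Hence $P_0h=0$ and $E=0$, so that $E'=\beta\,w\times e_1=O(k)$. By \eqref{req} and \eqref{Test} we have $r=O(k)$, and then $Lr=qv\cdot E'+S_w+O(k^2)$. Since $L^{-1}S_w$ is even, $j[h]=\sigma E'+O(k^2)$. We also have $\nabla\times(w\times e_1)=k\,w\times e_1$, and so
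\[
b=\frac{\sigma\beta}{c^2k}\,w\times e_1+O(k)=O(1).
\]
Now $w_1=0$ and $(w\times(w\times e_1))_1=-A_1^2$, while the last two terms in \eqref{Jid} are $O(k)$. Thus
\begin{equation}\label{J1}
J_1=-\frac{\sigma^2A_1^2}{c^2k}\,\beta+O(k)\qquad\text{for }|\beta|\leq k.
\end{equation}

We apply Cauchy's estimate to \eqref{J23} on a fixed disc and to \eqref{J1} on the disc $|\beta|\leq k$. Since $J_1=0$ when $A_1=0$, the stated expansions follow. The statements on zeros follow from analyticity.
\end{proof}

\subsection{Nonlinear growing solutions}

\begin{lemma}\label{lem.nl}
There is $\vartheta_1>0$, independent of the torus, with the following property. Let $U_*=(h_*,E_*,B_*)\in\cX$ be a real steady solution of \eqref{sys} such that
\[
\|\cP_{U_*}\|_{\cX\to\cY}+\sup_x\,(|w|+|E_*|+|h_*|_V)\leq\vartheta_1.
\]
If property {\rm(i)} of Definition \ref{def} holds with $0<\re\lambda<1$, then $U_*$ is a dynamo with exponent $\lambda$.
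\end{lemma}

\begin{proof}
Write $\cP=\cP_{U_*}$ and $\gamma=\re\lambda$. The perturbation $Y=U-U_*$ has to satisfy $(\partial_t+\cA)Y=\cP Y+\cN(Y)$.

\medskip
\noindent{\it Step 1.} Let $\re z>0$. Only finitely many frequencies satisfy $c|\xi|<2|z|$. If we remove the components $(P_0h,E,B)$ at these frequencies, the rest of $\cR(z)$ has norm at most $C$, by Lemma \ref{lem.res}. For small $\vartheta_1$, the operator $I-\cP\cR(z)$ is therefore a finite-rank perturbation of an invertible one. It is invertible for $\re z\geq1$, by \eqref{res1}. By the analytic Fredholm theorem \cite{GS}, a holomorphic family of Fredholm operators on a connected domain which is invertible at one point has a meromorphic inverse. Hence
\[
\cR_*(z)=\cR(z)(I-\cP\cR(z))^{-1}
\]
is meromorphic for $\re z>0$. For $\re\zeta>0$, $S\in\cY$ and an integer $l\geq0$, the function
\[
Y(t)=l!\,\operatorname*{Res}_{z=\zeta}\frac{\ee^{zt}\cR_*(z)S}{(z-\zeta)^{l+1}}
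\]
solves $(\partial_t+\cA)Y=\cP Y+t^l\ee^{\zeta t}S$. It is the product of $\ee^{\zeta t}$ and a polynomial in $t$ with coefficients in $\cX$.

\medskip
\noindent{\it Step 2.} Put $Y_1=\re(\ee^{\lambda t}Y_\lambda)$. By Step 1 we find successively real solutions of
\[
(\partial_t+\cA)Y_l=\cP Y_l+\sum_{i=1}^{l-1}\cN(Y_i,Y_{l-i}),\qquad l\geq2,
\]
each of which is a finite sum of polynomials times exponentials $\ee^{\zeta t}$ with $\re\zeta=l\gamma$. Choose $l_0$ with $l_0\gamma\geq2$, and let $Y^a=\sum_{l\leq l_0}Y_l$. Then $Z=Y-Y^a$ has to solve
\begin{equation}\label{Z}
(\partial_t+\cA)Z=\cP Z+2\cN(Y^a,Z)+\cN(Z)+S^a,
\end{equation}
where $\|S^a(t)\|_{\cY}=O(\ee^{2t})$ as $t\to-\infty$.

\medskip
\noindent{\it Step 3.} For $t_0\leq0$ define
\[
[Z]=\sup_{t\leq t_0}\ee^{-t}\|Z(t)\|_0+\|\ee^{-t}Z\|_{L^2(-\infty,t_0;\cX)}.
\]
The linear problem $(\partial_t+\cA)Z=S$ has a unique solution with
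\[
[Z]\leq C\|\ee^{-t}S\|_{L^2(-\infty,t_0;\cY)},
\]
where $C$ is independent of the torus and of $t_0$. Indeed, for each Fourier mode this is a variational evolution problem in $V\times\CC^6$. We solve it with zero data at a time tending to $-\infty$, which preserves the two constraints. The bound is the energy identity \eqref{energy} for $\ee^{-t}Z$, with $z$ replaced by $\partial_t+1$.

By \eqref{bil}, on the ball $[Z]\leq1$ the fixed point map associated with \eqref{Z} has Lipschitz constant at most $C(\vartheta_1+\sup_{t\leq t_0}\|Y^a\|+\ee^{t_0})$. Its value at $0$ is $O(\ee^{t_0})$. For small $\vartheta_1$ and sufficiently negative $t_0$ it is a contraction of this ball. Since $\gamma<1$, the solution $U=U_*+Y^a+Z$ has the asymptotics required in Definition \ref{def}. After decreasing $t_0$, Lemma \ref{lem.pos} shows that $U_*$ and $U$ are non-negative.
\end{proof}

\section{Proof of the main results}\label{sec.6}

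\subsection{Proof of Theorem \ref{thm1} and Corollary \ref{cor}}

We first construct the steady solution. By \eqref{gal0}, $U^0$ satisfies Maxwell's equations, and its residual in the kinetic equation is
\[
f=\eps^2\big\{\kappa\tau_u(mu\cdot v)+\Gamma(mu\cdot v,mu\cdot v)-m\,v\cdot\nabla_y(u\cdot v)\big\}.
\]
This is microscopic and even in $v$. Hence $L^{-1}f$ carries no charge and no current, and $v\cdot\nabla_xL^{-1}f$ is odd and therefore microscopic. It follows that $U^1=U^0+(L^{-1}f,0,0)$ satisfies Maxwell's equations and has a residual $f^1\in\cY$ of size $O(\eps^3)$. The function $U_\eps=U^1+\cR(0)S$ is a steady solution if
\[
(I-\cP_{U^1}\cR(0))S=f^1+\cN(\cR(0)S).
\]
The operator $\cK(0)$ is compact, so $I-\cK(0)$ is invertible by Lemma \ref{lem.ker}. By \eqref{conv}, the operator on the left has a uniformly bounded inverse. By \eqref{bil} and \eqref{scaled},
\[
\|\cN(\cR(0)S,\cR(0)S')\|_{\cY}\leq C\eps^{-1}\|S\|_{\cY}\|S'\|_{\cY}.
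\]
The contraction principle gives a real solution $S=O(\eps^3)$. Thus $\|U_\eps-U^0\|=O(\eps^2)$.

Next put $\cK_\eps(\mu)=\cP_{U_\eps}\cR(\eps^2\mu)$. The eigenvalues of $\cI_{u,\eta}$ are isolated. Let $D\subset\{\re\mu>0\}$ be any small closed disc centered at $\mu_0$. By Lemma \ref{lem.ker} and \eqref{conv}, the inverse of $I-\cK_\eps$ is bounded on $\partial D$, uniformly for small $\eps$. If $I-\cK_\eps$ were invertible on all of $D$, the maximum principle would give the same bound at $\mu_0$. This is impossible for small $\eps$, since $I-\cK(\mu_0)$ has a kernel. Moreover $I-\cK_\eps(\mu)$ is Fredholm of index zero, by \eqref{conv}. Hence there are $\mu_\eps\to\mu_0$ and $S_\eps\in\cY$ of norm one with $S_\eps=\cK_\eps(\mu_\eps)S_\eps$.

The function $\cR(\eps^2\mu_\eps)S_\eps$ is an eigenfunction for $\lambda_\eps=\eps^2\mu_\eps$. Let $B_\eps$ be its magnetic part. Since $\cK(\mu_0)$ is compact, every sequence $S_\eps$ with $\eps\to0$ has a subsequence that converges to a non-zero element of the kernel of $I-\cK(\mu_0)$. By Lemmas \ref{lem.lim} and \ref{lem.ker}, $\eps B_\eps$ then converges to an eigenfunction of $\cI_{u,\eta}$. So $B_\eps\neq0$ for small $\eps$, and $\re B_\eps\neq0$ after multiplication by a constant. Since $\|\cP_{U_\eps}\|_{\cX\to\cY}+\|U_\eps\|=O(\eps)$, Lemma \ref{lem.nl} completes the proof of Theorem \ref{thm1}.

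For the corollary, note that $\cI_{\Lambda u,\eta}=\Lambda\cI_{u,\eta/\Lambda}$ has an eigenvalue of real part at least $\gamma_0\Lambda$ when $\Lambda$ is large. It has the eigenvalue $0$ only if $1/\Lambda$ is an eigenvalue of the compact operator $B\mapsto(-\eta\Delta)^{-1}\nabla\times(u\times B)$. This excludes a discrete set of $\Lambda$. We conclude by Theorem \ref{thm1}, because $\|\nabla_xw\|_{L^\infty}=\eps^2\Lambda\|\nabla u\|_{L^\infty}$. \qed

\subsection{Proof of Theorem \ref{thm2}}\label{sec.pf2}

Here $y=kx$, and the constants may depend on $k$.

\medskip
\noindent{\it Step 1.} The implicit function theorem applied to
\[
U=\cR(0)\big(\delta\kappa\tau_W(1+h)+\cN(U)\big)
\]
gives a unique small steady solution of this equation on $\T^3$. It is real and analytic in $\delta$,
\[
U_\delta=\delta U^{(1)}+\delta^2U^{(2)}+O(\delta^3),
\]
where $U^{(1)}$ is the solution of \eqref{cell} for $\beta=0$. Let $R=R_{\pi/2}$ and $y'=Ry-\frac\pi2e_3$. One checks from \eqref{abc} that $W(y')=RW(y)$. The system is therefore invariant under
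\[
\mathsf G(h,E,B)(y,v)=\big(h(y',Rv),\,R^{-1}E(y'),\,R^{-1}B(y')\big),
\]
and $\mathsf GU_\delta=U_\delta$ by uniqueness. We let $\mathsf G$ act on sources as it does on $h$.

\medskip
\noindent{\it Step 2.} We look for an eigenfunction $\ee^{iKx_3}Y$, where $Y=(h,E,B)$ is $2\pi$-periodic in $y$ and $\mathsf GY=iY$. The factor $\ee^{iKx_3}$ replaces each frequency $\xi\in k\Z^3$ by $\xi+Ke_3$, and the resulting equations still commute with $\mathsf G$. The symmetry forces $P_0\av h=0$ and $P_0(v_3\av h)=0$. It also forces $\av E$, $\av B$ and $\av j$ to be multiples of $e_+=e_1+ie_2$. We set
\[
\av B=e_+,\qquad\av E=pe_+,\qquad\av j=\cJ e_+.
\]
Since $ie_3\times e_+=e_+$, the averaged Maxwell equations reduce to
\begin{equation}\label{mean}
\lambda=-Kp,\qquad\cJ=K(c^2+p^2).
\end{equation}

Let $p$ and $K$ be small, let $\lambda=-Kp$, and let $S\in\cY$ satisfy $\mathsf GS=iS$. We define $Y(S,p,K)$ as follows. Its mean fields are as above, and
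\begin{equation}\label{meanh}
\av h=(\lambda+iKP_1v_3+L)^{-1}(\av S+p\,qv\cdot e_+)\in V_1.
\end{equation}
For $\xi\neq0$ we solve \eqref{res} with $(\lambda,\xi+Ke_3)$ in place of $(z,\xi)$. To do so we eliminate the fields by \eqref{fields}. For $\lambda=K=0$, the resulting operator from $V$ to $V'$ has an inverse that is bounded uniformly in $|\xi|\geq k$, by Lemma \ref{lem.T} and \eqref{subst}. For small $\lambda$ and $K$ the operator changes by $O(|\lambda|+|K|)$, uniformly in $\xi$. Thus $Y(S,p,K)\in\cX$ is well defined, affine in $S$ and analytic in $(p,K)$, and it satisfies $\mathsf GY=iY$.

For small $\delta$, the equation $S=\cP_{U_\delta}Y(S,p,K)$ is solved by a Neumann series. This defines an analytic function $\cJ(\delta,p,K)$, and only the second equation in \eqref{mean} remains to be solved.

\medskip
\noindent{\it Step 3.} For $\delta=0$ we have $S=0$, and \eqref{meanh} gives $\cJ=p(\sigma+O(K))$. The function $Y(0,p,K)$ is independent of $y$, while $W$ and $U^{(1)}$ have zero mean. Hence $\av S=O(\delta^2)$, and there is a constant $\tilde\alpha\in\CC$ such that
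\[
\cJ=\sigma p+\delta^2\tilde\alpha+O\big(|p||K|+\delta^2(\delta+|p|+|K|)\big).
\]
To find $\tilde\alpha$ we take $p=K=0$, so that $\cJ=\langle\av S,\psi\rangle$. Then $Y=(0,0,e_+)+\delta Y'+O(\delta^2)$, with $Y'=\cR(0)(-\Omega_{e_+}h^{(1)})$. If $h'$ is the kinetic part of $Y'$, we obtain
\[
\tilde\alpha=\av\big\langle\kappa\tau_Wh'+2\cN(U^{(1)},Y')-\Omega_{e_+}h^{(2)},\psi\big\rangle.
\]
Taking the real part replaces $e_+$ by $e_1$. The last term then vanishes, because $\Omega_{e_1}\psi=0$. Differentiation of \eqref{cell} shows that $\re Y'=\partial_\beta U^{(1)}|_{\beta=0}$. By \eqref{J}, we conclude that $\re\tilde\alpha=\alpha$.

The implicit function theorem now solves \eqref{mean}. For $|K|\leq|\alpha|\delta^2/(2c^2)$ it gives
\[
p=\sigma^{-1}(c^2K-\delta^2\tilde\alpha)+O(\delta^3),\qquad\re\lambda=\sigma^{-1}K\big(\alpha\delta^2-c^2K+O(\delta^3)\big).
\]
We take $K=\pm k/N$ with the sign of $\alpha$. Then $\ee^{iKx_3}Y$ is periodic on the long torus, \eqref{rate} holds, and $0<\re\lambda<1$. By Lemma \ref{lem.bil}, the norm of $\cP_{U_\delta}$ on this torus is $O(\delta)$, uniformly in $N$. So Lemma \ref{lem.nl} applies. If $A_1=0$, all the constructions can be carried out for functions independent of $x_1$ and $x_2$. \qed

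\subsection{Proof of Theorem \ref{thm3}}

Let $|K|\leq k/4$, and put $k'=k-K$ and $\theta=k'x_3$. We look for a steady solution of the form
\begin{equation}\label{ansatz}
\Big(h(\theta,R_{Kx_3}v),\ E_3(\theta)e_3,\ R_{-Kx_3}\big(\beta e_1+b(\theta)\big)\Big),
\end{equation}
where $U=(h,E_3e_3,b)$ is $2\pi$-periodic in $\theta$, $b_3=0$, and $P_0h$, $E_3$ and $b$ have zero mean. The wind is $\delta R_{-kx_3}e_1$, and in the rotating frame it becomes $\delta W$ with $W=R_{-\theta}e_1$. By rotation invariance, \eqref{ansatz} solves \eqref{sys} if
\begin{equation}\label{rot}
\left\{
\begin{aligned}
&(k'v_3\partial_\theta+Kv_3\partial_\varphi+L+\Omega_{\beta e_1})h-qv_3E_3=S:=\delta\kappa\tau_W(1+h)+\cN(U),\\
&k'\partial_\theta E_3=\rho[h],\qquad c^2(k'e_3\times\partial_\theta b+Kb)=j[h]-\av j[h],
\end{aligned}\right.
\end{equation}
and
\begin{equation}\label{amp}
\av j[h]=c^2K\beta e_1.
\end{equation}

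For given $S\in\cY$, Lemma \ref{lem.T} and \eqref{subst} determine $h$ and $E_3$, and they show that $j_3$ is independent of $\theta$. On the Fourier mode $n\neq0$, the operator $k'e_3\times\partial_\theta+K$ acting on horizontal vectors has eigenvalues $K\pm nk'$. Their modulus is at least $k/2$, so $b$ is determined as well. The map $S\mapsto U$ is bounded from $\cY$ to $\cX$, uniformly in $K$. By the contraction principle, \eqref{rot} has for small $\delta$ a unique small solution. It is real, continuous in $\delta$, and satisfies
\[
U=\delta U_K^{(1)}+O(\delta^2)
\]
uniformly in $K$, where $U^{(1)}_K$ contains only the modes $n=\pm1$.

Let $R'=\operatorname{diag}(1,-1,-1)$. The system \eqref{rot} is invariant under $(\theta,v)\mapsto(-\theta,R'v)$, with the fields rotated by $R'$. By uniqueness $\av j=R'\av j$, so $\av j$ is parallel to $e_1$. Averaging the first equation of \eqref{rot}, we find $\av j=\delta^2(J_K+O(\delta))e_1$, where
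\[
J_K=j_1\Big[(L+\Omega_{\beta e_1}+Kv_3\partial_\varphi)^{-1}\av\big(\kappa\tau_Wh_K^{(1)}+\cN(U_K^{(1)})\big)\Big].
\]

We claim that $J_K\to J$ as $K\to0$. By the uniform bounds and uniqueness, the two Fourier coefficients of $h^{(1)}_K$ converge weakly in $V$, hence strongly in $H$, to those of the solution of \eqref{cell}. The coefficients of the fields converge too. In each product that occurs in $\cN$, at most one factor carries a velocity derivative, see \eqref{Gamma}. The averaged source therefore converges weakly in $V_1'$, say to $S_0$. Using Lemma \ref{lem.T} once more, together with $\Omega_{e_1}\psi=0$, we get
\[
J_K\to j_1\big[(L+\Omega_{\beta e_1})^{-1}S_0\big]=\langle S_0,\psi\rangle=J.
\]

Equation \eqref{amp} now reads $\delta^2(J_K+O(\delta))=c^2K\beta$. Take $K=\pm k/N$ with the sign of $J$. For large $N$, the intermediate value theorem gives a solution $\delta_N$ with the stated asymptotics. When $x_3$ increases by $2\pi N/k$, both $Kx_3$ and $\theta$ change by multiples of $2\pi$, so \eqref{ansatz} is periodic. The frequencies $\pm K+nk'$ of its magnetic field are all different from zero, so $\av B=0$. The stated bound follows from $\|U\|\leq C\delta_N$. Finally, Lemma \ref{lem.pos} applies to \eqref{rot}, since it requires no smallness of the magnetic field. The solution is therefore non-negative. \qed

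\section{Appendix}\label{sec.7}

\noindent{\it Proof of \eqref{Jid}.}
We first show that $\nabla_v\psi\in V$. The equation $L\psi=qv_1$ can be written as
\[
-M^{-1}\nabla_v\cdot(M\mathsf A\nabla_v\psi)=f:=qv_1-M^{-1}\nabla_v\cdot(MG),
\]
where
\[
\mathsf A_s=\frac{\kappa_s}{m_s}I+\sum_r\frac{\nu_{sr}}{m_s^2}\,\Phi*M_r,\qquad G_s=\sum_r\frac{\nu_{sr}}{m_sm_r}\,\Phi*(M_r\nabla\psi_r).
\]
The matrix $\mathsf A$ is bounded, Lipschitz and uniformly positive, and $G$ is bounded. Since $\nabla\Phi\in L^1+L^\infty$ and $M_r\nabla\psi_r\in L^1\cap L^2$, we have $\nabla G\in L^2+L^\infty$. Thus $f\in H$ and $\psi\in H^2_{\rm loc}$. The derivative $\psi_i=\partial_{v_i}\psi$ satisfies
\[
-M^{-1}\nabla_v\cdot(M\mathsf A\nabla_v\psi_i)=\partial_{v_i}f+M^{-1}\nabla_v\cdot(M\,\partial_{v_i}\mathsf A\,\nabla_v\psi)-m(\mathsf A\nabla_v\psi)_i.
\]
The right-hand side belongs to $V'$ by \eqref{gauss}. Pairing with $\chi_\ell^2\psi_i$ and letting $\ell\to\infty$, we obtain $\psi_i\in V$.

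We may therefore pair \eqref{gal} with $\psi$ and extend the result by density to all $r\in V$. This gives
\begin{equation}\label{A1}
\big\langle\kappa\tau_wr+\Gamma(mw\cdot v,r)+\Gamma(r,mw\cdot v),\psi\big\rangle=w_1\rho[r]-\langle Lr,w\cdot\nabla_v\psi\rangle.
\end{equation}
Now insert $h=mw\cdot v+r$ into \eqref{J}. The terms $\tau_w(mw\cdot v)$, $\tau_E(mw\cdot v)$ and $\Gamma(mw\cdot v,mw\cdot v)$ are even, so they vanish against $\psi$. By \eqref{gal0} we have $-\langle\Omega_b(mw\cdot v),\psi\rangle=\sigma(w\times b)_1$. Together with \eqref{A1}, this yields
\begin{equation}\label{A2}
J=\av\Big(w_1\rho[h]+\sigma(w\times b)_1-\langle Lr,w\cdot\nabla_v\psi\rangle+\big\langle\cN(r,E,b),\psi\big\rangle\Big).
\end{equation}
By \eqref{req},
\[
-Lr=v\cdot\nabla_xr+\Omega_{B_0}r-qv\cdot E'-S_w.
\]
We pair the last three terms with the even function $w\cdot\nabla_v\psi$. The term with $E'$ is odd and gives zero. By isotropy of $L$, the term with $S_w$ gives a linear combination, with constant coefficients, of $w_1\nabla\cdot w$, $w\cdot\nabla w_1$ and $\partial_{x_1}|w|^2$. Its average is zero. Finally, applying $w\cdot\nabla_v$ to $\Omega_{B_0}\psi=0$ gives $\Omega_{B_0}(w\cdot\nabla_v\psi)=-\frac qm(w\times B_0)\cdot\nabla_v\psi$. Hence
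\[
\langle\Omega_{B_0}r,w\cdot\nabla_v\psi\rangle=\Big\langle\frac qm\tau_{w\times B_0}r,\psi\Big\rangle.
\]
This term changes $E$ into $E'$ in the last term of \eqref{A2}, and \eqref{Jid} follows. The computation is bilinear, so it also holds for the complex values of $\beta$ used in Section \ref{sec.5}. \qed

\end{document}
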